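\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pe}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{assu}{Assumption}[section]
\newtheorem*{mainlemm}{Main Lemma}

\begin{document}

\title{On non-existence of global minimizers for random Lagrangian systems on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that randomly kicked Lagrangian systems on the real line almost surely have no global minimizers. The result covers all slopes at once. It holds for every kinetic term whose second derivative lies between two positive constants, and for translation-invariant kicks with a Gaussian component. The probability that some minimizer on $[-n,n]$ visits a given unit box of the phase space decays as a power of $n$. The same bound holds uniformly at positive temperature, where it excludes bi-infinite polymer measures. We use neither exact solvability nor any unproved hypothesis on the shape function.
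\end{abstract}

\section{Introduction}

The long-time behaviour of the randomly forced Burgers equation is governed by the action-minimizing trajectories of a random Lagrangian system. We study such systems on the real line, with a force that acts by independent kicks:
\[
L(x,v,t)=L_0(v)+\sum_{j\in\Z}F_j(x)\,\delta(t-j).
\]
If $H_0$ is the Legendre transform of $L_0$, minimizers of the action are the characteristics of the Hamilton--Jacobi equation
\[
u_t+H_0(u_x)=\sum_{j\in\Z}F_j(x)\,\delta(t-j).
\]
For $L_0=v^2/2$, the derivative $u_x$ solves the inviscid Burgers equation. A \emph{global minimizer} is a trajectory, defined for all times, whose action cannot be lowered by changing it on a bounded time interval. One can think of it as a characteristic that comes from the infinite past and is never absorbed by a shock.

On a compact configuration space the global minimizer organizes the whole dynamics. Under non-degeneracy conditions it exists and is unique \cite{EKMS,IK}. Its hyperbolicity on the circle was proved in \cite{EKMS}. Boritchev and Khanin \cite{BoK} gave a short proof under nearly optimal conditions, by showing that the set of points visited at a fixed time by long minimizers shrinks exponentially fast. Khanin and Zhang \cite{KZ} proved hyperbolicity for kicked systems on tori of any dimension.

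The opposite picture is expected on a non-compact space. The introduction of \cite{BoK} records the belief that translation-invariant systems have no global minimizers at all; see also the discussion in \cite{BaK}. The theory on the line has since advanced considerably. One-sided minimizers, polymer measures and stationary solutions have been constructed for each prescribed asymptotic slope \cite{BCK,Ba,BL,Li}. These results hold almost surely for a fixed slope. They leave out a random exceptional set of slopes, and a global minimizer could have such a slope.

The same difficulty is familiar from the bigeodesic problem in first- and last-passage percolation. There, bi-infinite geodesics and polymers have been excluded in prescribed directions under various assumptions \cite{LN,DH,JR}. The results known to us that treat all directions at once use exact solvability \cite{BHS,BBS,BS} or unproved hypotheses on curvature and fluctuations \cite{Al}.

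In this paper we prove the conjecture for kicked systems on the line, when the kicks have a Gaussian component. As far as we know, this is the first result covering all slopes for a non-integrable random Lagrangian system. We also obtain a quantitative counterpart of the shrinking property of \cite{BoK}: the set of phase points visited at time $0$ by minimizers on $[-n,n]$ recedes to infinity at least as fast as a power of $n$.

The proof is a counting argument. Consider a window of length $\ell$. A long minimizer passing through the window feels its distant endpoints only through two functions, the action from the past and the action to the future. In dimension one these functions are ordered. As the slope runs over a unit range, they run through about $\ell$ essentially different pairs. This is also the number of unit intervals in the window, so the count alone is borderline. The key point is that passing from one pair to the next rarely moves the minimizer. We prove this by Gaussian integration by parts in the direction of a step function, whose jump follows the interface between two competing boundary conditions. The interface is determined by the past, so one side of the resulting identity involves only a martingale. The interface also separates the two minimizers, so all terms on the other side have the same sign.

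\medskip
We close with two remarks. The first concerns the origin of the tools. The gain obtained by perturbing the noise in a thin strip goes back to the fluctuation bounds of \cite{WA,NP}. Dembin, Elboim and Peled \cite{DEP} combined perturbations with the ordering of geodesics to prove quantitative coalescence. Our interface is a version of the competition interface of \cite{FP}, and Gu and Quastel \cite{GQ} used Gaussian integration by parts for one-dimensional polymers for a different purpose. The estimates of Section~\ref{straightsec} follow the methods of Newman \cite{Ne} and Alexander \cite{Al97}, together with the shear argument of Bakhtin and Dow \cite{BD}.

The second remark concerns what is not proved here. We do not treat white-in-time forcing, kicks without a Gaussian component, or $\R^d$ with $d\ge2$. The argument uses the order of the line in an essential way. We have not optimized the exponent $1/100$ below; KPZ scaling suggests that its true value is $1/3$.

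\section{Assumptions and main results}

\begin{assu}\label{ass}
(i) $L_0\in C^2(\R)$, and $\kappa^{-1}\le L_0''\le\kappa$ for some $\kappa\ge1$.

(ii) The kicks have the form
\[
F_j(x)=\int_\R\varphi(x-y)\,W_j(dy)+G_j(x),
\]
where the $W_j$ are independent Gaussian white noises on $\R$. The function $\varphi\ge0$ is smooth, is supported in $[-1,1]$, and satisfies $\varphi(0)>0$.

(iii) The $G_j$ are independent identically distributed continuous random functions, independent of the white noises. Their law is translation-invariant, and $|G_j|\le G_*$ for a deterministic constant $G_*$.
\end{assu}

One may take $G_j=0$, and $\varphi$ may be arbitrarily small. This assumption is in force throughout. The letters $c,C$ denote positive constants that depend only on $\kappa$, $\varphi$ and $G_*$. The probability space is assumed complete, so that events defined by the existence of suitable endpoints are measurable.

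Minimizers are linear between kicks. From now on all times are integers, and a \emph{path} on $[s,t]$ is a sequence $\gamma=(\gamma_s,\dots,\gamma_t)$ of real numbers. Its action is
\[
A(\gamma)=\sum_{j=s}^{t-1}L_0(\gamma_{j+1}-\gamma_j)+\sum_{j=s+1}^{t-1}F_j(\gamma_j).
\]
Almost surely each $F_j$ grows at most logarithmically in $x$, so the minima and integrals below are finite.

\begin{defi}
Let $M\ge0$. A path on $[s,t]$ is an $M$-minimizer if its action exceeds by at most $M$ the least action of paths with the same endpoints. A sequence $\gamma:\Z\to\R$ is a global $M$-minimizer if all its restrictions to finite intervals are $M$-minimizers. For $M=0$ we speak of minimizers and global minimizers.
\end{defi}

\begin{defi}
Let $\nu>0$. The free energy is
\[
A_{s,t}(x,y)=-\nu\log\int e^{-A(\gamma)/\nu}\,d\gamma_{s+1}\cdots d\gamma_{t-1},\qquad \gamma_s=x,\quad\gamma_t=y.
\]
The polymer measure $\Pi_{s,t}^{x,y}$ is the probability measure on these paths with density proportional to $e^{-A(\gamma)/\nu}$. A bi-infinite polymer measure is a probability measure on $\R^\Z$ under which, for all $s<t$, the conditional law of $\gamma|_{[s,t]}$ given $(\gamma_j)_{j\notin(s,t)}$ is $\Pi_{s,t}^{\gamma_s,\gamma_t}$.
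\end{defi}

For $L_0=v^2/2$, the Hopf--Cole formula shows that $\nu/2$ is the viscosity in the Burgers equation. By a \emph{unit box} we mean a set of paths of the form
\[
B=\{\gamma:\ \gamma_0\in[x,x+1],\ \gamma_1\in[y,y+1]\}.
\]

\begin{theo}\label{main}
There exists $C$ such that the following holds for every unit box $B$, every $n\ge2$ and every $M\ge0$.

(a) For every $\nu\in(0,1]$,
\[
\Pe\big(\Pi_{-n,n}^{a,b}(B)\ge e^{-M/\nu}\text{ for some }a,b\in\R\big)\le Ce^{CM^2}n^{-1/100}.
\]

(b) The probability that $B$ contains an $M$-minimizer on $[-n,n]$ is at most $Ce^{CM^2}n^{-1/100}$.
\end{theo}

\begin{cor}\label{maincor}
(i) Almost surely there is no global minimizer, and no global $M$-minimizer for any $M$.

(ii) Almost surely, for all large $n$, every minimizer on $[-n,n]$ satisfies $|\gamma_0|+|\gamma_1|\ge n^{1/250}$.

(iii) For every $\nu>0$, almost surely there is no bi-infinite polymer measure.
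\end{cor}

We work with $\nu\in(0,1]$, and no constant depends on $\nu$. Statements about minimizers will follow by letting $\nu\to0$.

We use the following \emph{shear} several times. The substitution $\gamma_j\mapsto\gamma_j+w+vj$ replaces the kicks by $F_j(\cdot+w+vj)$, which have the same joint law, and replaces $L_0$ by $L_0(\cdot+v)$. Moreover, adding an affine function to $L_0$ changes the action only by a function of the endpoints. Both operations preserve Assumption~\ref{ass}. So we can move any straight line to $x=0$ and then assume that $L_0(0)=L_0'(0)=0$.

The next two lemmas say that polymers are nearly straight. They are proved in Section~\ref{straightsec}. Put $e_m(x)=\E A_{0,m}(0,x)$, so that $\E A_{s,t}(x,y)=e_{t-s}(y-x)$.

\begin{lemm}\label{shape}
The limit $\alpha(v)=\lim_m e_m(mv)/m$ exists. The function $\alpha$ is convex, and $\alpha'$ is $\kappa$-Lipschitz. The functions $e_m$ are $C^1$, and
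\[
|\alpha-L_0|+|\alpha'-L_0'|\le C,\qquad |e_m'(x)-\alpha'(x/m)|\le Cm^{-1/4}\log(2m).
\]
\end{lemm}

We do not know that $\alpha$ is strictly convex. For this reason we measure the direction of a path by its \emph{momenta}
\[
p_{s,t}=\alpha'(v_{s,t}),\qquad\text{where } v_{s,t}=\frac{\gamma_t-\gamma_s}{t-s}.
\]

\begin{lemm}\label{straight}
For every large $n$ there is an event $\Omega_n$, with $\Pe(\Omega_n)\ge1-C/n$, on which the following holds. Let $a,b\in\R$ and $N=n+|a|+|b|$. Outside a set of $\Pi_{-n,n}^{a,b}$-measure at most $N^{-1/\nu}$, paths satisfy
\begin{equation}\label{str}
|p_{s,t}-p_{-n,n}|\le C\sqrt{\log N}\,(t-s)^{-1/4}\qquad\text{for all }-n\le s<t\le n.
\end{equation}
\end{lemm}

For large $n$ we fix the scales
\begin{equation}\label{scales}
\tau=\lfloor n^{1/4}\rfloor,\qquad \ell=\tau^{5/6},\qquad \eps=\tau^{-1/4}\log n.
\end{equation}
Let $P$ be a closed interval of length $\eps$, and let $3P$ be the concentric closed interval of length $3\eps$. The corresponding velocities form the non-empty compact interval $V_P=(\alpha')^{-1}(3P)$. Let $\Gamma_P$ be the set of paths on $[-n,n]$ such that
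\begin{equation}\label{gammaP}
\gamma_0\in[-2,3],\qquad p_{-n,n}\in P,\qquad |p_{s,t}-p_{-n,n}|\le(t-s)^{-1/4}\log n\ \text{ for all }s<t.
\end{equation}
Finally, let $E_P$ be the event that $\Pi_{-n,n}^{a,b}(\Gamma_P)\ge1-e^{-3/\nu}$ for some $a,b$.

\begin{mainlemm}
For large $n$ and every $P$ we have $\Pe(E_P)\le C\eps$. If moreover $|V_P|\le\ell/(12\tau)$, then
\[
\Pe(E_P)\le C\eps\,\tau^{-1/12}.
\]
\end{mainlemm}

The main lemma is proved in Section~\ref{mainsec}. We first deduce the theorem and its corollary.

\begin{proof}[Proof of Theorem~\ref{main}]
By the shear we may assume that $B=\{\gamma_0,\gamma_1\in[0,1]\}$ and $L_0(0)=L_0'(0)=0$. Lemma~\ref{shape} then gives
\begin{equation}\label{growth}
c|v|-C\le|\alpha'(v)|\le C(1+|v|).
\end{equation}
We may also assume that $n$ is large and $M<\log n$, since otherwise the bounds are trivial for large $C$. Write $\Pi^{a,b}=\Pi_{-n,n}^{a,b}$. Call $(a,b)$ \emph{admissible} if $N\le n^2$ and $|\alpha'((b-a)/2n)|\le\log n$.

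Suppose that $\Omega_n$ occurs and $\Pi^{a,b}(B)\ge e^{-M/\nu}$. Since $e^{-M/\nu}>N^{-1/\nu}$, some path in $B$ with endpoints $a,b$ satisfies \eqref{str}. For this path $|p_{0,1}|\le C$, so all its momenta are at most $C\sqrt{\log N}$ in absolute value. By \eqref{growth}, $N\le Cn\sqrt{\log N}$. Hence $(a,b)$ is admissible. It therefore suffices to estimate the probability of the first of the two events
\begin{align*}
E_1&=\{\Pi^{a,b}(\gamma_0\in[0,1])\ge e^{-M/\nu}\text{ for some admissible }(a,b)\},\\
E_2&=\{\Pi^{a,b}(\gamma_0\notin[-2,3])\le e^{-4/\nu}\text{ for some admissible }(a,b)\}.
\end{align*}

Replace $W_0$ by $W_0-h$, where $h=(M+4)\mathbf 1_{[-1,2]}/\int\varphi$. This lowers $F_0$ by $M+4$ on $[0,1]$ and does not change it outside $[-2,3]$. The ratio
\[
\Pi^{a,b}(\gamma_0\notin[-2,3])\big/\Pi^{a,b}(\gamma_0\in[0,1])
\]
is thus multiplied by $e^{-(M+4)/\nu}$, so the shift maps $E_1$ into $E_2$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
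\begin{equation}\label{CM}
\Pe(E_1)\le e^{\|h\|_2^2/2}\,\Pe(E_2)^{1/2}\le Ce^{CM^2}\Pe(E_2)^{1/2}.
\end{equation}

Cover $[-\log n,\log n]$ by at most $C\tau^{1/4}$ consecutive intervals $P$ of length $\eps$. For admissible endpoints, \eqref{str} implies the last condition in \eqref{gammaP}. Also $e^{-4/\nu}+n^{-1/\nu}\le e^{-3/\nu}$. Hence $E_2\cap\Omega_n\subset\bigcup_PE_P$.

Each point belongs to at most four of the intervals $3P$, so \eqref{growth} gives $\sum_P|V_P|\le C\log n$. The number of $P$ with $|V_P|>\ell/(12\tau)$ is therefore at most $C\tau^{1/6}\log n$. We use the first bound of the main lemma for these intervals and the second bound for all others:
\[
\Pe(E_2)\le\frac Cn+C\tau^{1/6}(\log n)\,\eps+C\tau^{1/4}\eps\,\tau^{-1/12}\le Cn^{-1/48}\log^2n.
\]
Together with \eqref{CM}, this proves (a).

Now suppose that $B$ contains an $M$-minimizer on $[-n,n]$ with endpoints $a,b$. The action is continuous and grows quadratically in the interior coordinates, and $B$ is the closure of its interior. By Laplace's method, $-\nu\log\Pi^{a,b}(B)$ converges as $\nu\to0$ to a number not exceeding $M$. So the event in (a), with $M+1$ in place of $M$, occurs for all small $\nu$. Fatou's lemma gives (b).
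\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
A global $M$-minimizer lies in one of the countably many unit boxes with integer corners, and is an $M$-minimizer on every $[-n,n]$. For a given box and a given integer $M$ this has probability zero. This proves (i).

The set $\{|\gamma_0|+|\gamma_1|\le(2n)^{1/250}\}$ is covered by $Cn^{1/125}$ unit boxes. It contains a minimizer on $[-n,n]$ with probability at most $Cn^{-1/500}$. Restrictions of minimizers are minimizers, so (ii) follows from the Borel--Cantelli lemma along $n=2^k$.

For (iii) we may assume that $\nu=1$, after dividing $L_0$ and the kicks by $\nu$. A bi-infinite polymer measure gives mass at least $e^{-M}$ to some unit box $B$ with integer corners, for some integer $M$. This mass is an average of the numbers $\Pi_{-n,n}^{a,b}(B)$ over $(a,b)$. So the event in Theorem~\ref{main}(a) occurs for every $n$, which has probability zero.
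\end{proof}

\section{Proof of the main lemma}\label{mainsec}

We first recall the standard monotonicity property of one-dimensional polymers. For a function $g$ on an interval $K$ put
\[
\mathcal Tg(y)=-\nu\log\int_Ke^{-(g(x)+L_0(y-x))/\nu}\,dx .
\]
Then
\begin{equation}\label{mono}
g-\tilde g\text{ strictly increasing}\quad\Longrightarrow\quad\mathcal Tg-\mathcal T\tilde g\text{ strictly increasing}.
\end{equation}
Indeed, $(\mathcal Tg)'(y)$ is the mean of the strictly decreasing function $x\mapsto L_0'(y-x)$ under the probability measure proportional to the integrand. Replacing $g$ by $\tilde g$ multiplies this measure by a strictly increasing density, which lowers the mean.

For $a<a'$ the function $L_0(\cdot-a)-L_0(\cdot-a')$ is strictly increasing. Iterating \eqref{mono}, we obtain
\begin{equation}\label{monge}
A_{s,t}(a,b)+A_{s,t}(a',b')<A_{s,t}(a,b')+A_{s,t}(a',b),\qquad a<a',\quad b<b'.
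\end{equation}

\subsection{Counting boundary conditions}

We prove both bounds of the main lemma together. For the first bound put $T=0$ and $v=0$. For the second put $T=\tau$ and choose $v\in V_P$. Consider the strip with cross-sections
\[
K_t=[vt-\ell,vt+\ell],\qquad |t|\le T.
\]
Given continuous functions $g$ on $K_{-T}$ and $f$ on $K_T$, let $\pi^{g,f}$ be the probability measure on $\prod_{|t|\le T}K_t$ with density
\begin{equation}\label{strip}
\exp\Big(-\frac1\nu\Big[g(\gamma_{-T})+\sum_{t=-T}^{T-1}L_0(\gamma_{t+1}-\gamma_t)+\sum_{t=-T}^{T}F_t(\gamma_t)+f(\gamma_T)-\mathcal E(g,f)\Big]\Big).
\end{equation}
Here $\mathcal E(g,f)$ is the normalizing constant. We write $\pi_t^{g,f}$ for the law of $\gamma_t$.

Fix a $1$-Lipschitz function $\chi:\R\to[0,1]$ that equals $1$ on $[-2,3]$ and vanishes outside $[-3,4]$. Put $\chi_{t,k}(x)=\chi(x-vt-k)$ for $k\in\Z$. Then
\begin{equation}\label{chi}
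\sum_k\chi_{t,k}\le C,\qquad\sum_k|\chi_{t,k}(x)-\chi_{t,k}(z)|\le C\min(|x-z|,1).
\end{equation}
We compare two probability measures $\pi,\tilde\pi$ on paths in the strip by
\[
\rho(\pi,\tilde\pi)=\sum_{|t|\le T}\sum_{k\in\Z}\Big|\int\chi_{t,k}\,d\pi_t-\int\chi_{t,k}\,d\tilde\pi_t\Big|.
\]
Clearly $\rho\le C(T+1)$. The following improvement is proved in Section~\ref{ibpsec}.

\begin{lemm}\label{key}
Let $T\ge1$, and let $g,\tilde g,f$ be deterministic. If $g-\tilde g$ is strictly increasing on $K_{-T}$, with oscillation at most $1$, then
\[
\E\,\rho(\pi^{g,f},\pi^{\tilde g,f})\le C\sqrt{T\ell}.
\]
The same bound holds when $g$ is kept fixed and $f$ is changed in this way on $K_T$.
\end{lemm}

Put $m=\lfloor n/2\rfloor$ and
\[
g_a(x)=A_{-m,-T}(a,x),\qquad f_b(y)=A_{T,m}(y,b),\qquad\pi^{a,b}=\pi^{g_a,f_b}.
\]
Thus $\pi^{a,b}$ is the law of $\gamma|_{[-T,T]}$ under $\Pi_{-m,m}^{a,b}$, conditioned on staying in the strip. The family $(g_a)$, the family $(f_b)$ and the kicks at times $|t|\le T$ are independent.

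\medskip
\emph{Step 1: a grid of endpoints.} Define
\[
q^-(a)=\alpha'\Big(\frac{-vT-a}{m-T}\Big),\qquad q^+(b)=\alpha'\Big(\frac{b-vT}{m-T}\Big).
\]
These functions are continuous, monotone and onto. For $i\in\Z$ choose $a_i,b_i$ with $q^-(a_i)=q^+(b_i)=i/\ell$. The $a_i$ decrease and the $b_i$ increase. Let $\mathcal R$ be the union of the rectangles
\[
R_i=[a_{i+2},a_{i-1}]\times[b_{i-1},b_{i+2}]
\]
over those $i$ for which $[i/\ell,(i+1)/\ell]$ meets $P$. Since $\eps\ell\ge1$, there are at most $C\eps\ell$ such rectangles.

Put $\lambda(a)=g_a(-vT+\ell)-g_a(-vT-\ell)$. By \eqref{monge}, $\lambda$ is strictly decreasing. For $a<a'$ the function $g_a-g_{a'}$ is strictly increasing on $K_{-T}$, with oscillation $\lambda(a)-\lambda(a')$. By \eqref{scales},
\begin{equation}\label{small}
n^{-1/4}\log n+\ell/n=o(1/\ell).
\end{equation}
Hence Lemma~\ref{shape} gives
\[
\E\lambda(a)=\int_{-\ell}^{\ell}e_{m-T}'(-vT+y-a)\,dy=2\ell\,q^-(a)+O(1).
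\]
So $X_i=\lambda(a_{i+1})-\lambda(a_i)$ satisfies $\E X_i\le C$. The function $\lambda$ is continuous, and we divide $[a_{i+1},a_i]$ into $\lceil X_i\rceil$ intervals on which it varies by equal amounts, each at most $1$. We divide the intervals $[b_i,b_{i+1}]$ in the same way, using the functions $f_b$ on $K_T$.

These subdivisions define a grid in each $R_i$. Let $\mathcal G$ be the graph formed by the vertices and edges of all these grids. It has the following properties.
\begin{itemize}
\item It is connected, because $R_i$ and $R_{i+1}$ share the vertex $(a_i,b_i)$.
\item It is determined by the kicks at times $|t|>T$.
\item Its expected number of edges is at most $C\eps\ell$, because the two subdivisions are independent.
\item Along each edge exactly one of $g_a,f_b$ changes, by a strictly monotone function with oscillation at most $1$.
\end{itemize}
Moreover, for every $(a,b)\in\mathcal R$ there is a vertex $o$ whose two boundary functions differ from $g_a$ and $f_b$ by functions with oscillation at most $1$. By \eqref{strip}, this vertex satisfies
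\begin{equation}\label{vertex}
\pi^o\le e^{2/\nu}\pi^{a,b}.
\end{equation}

\medskip
\emph{Step 2: translates of $E_P$ are detected by the grid.} Let $|t|\le T$ and $|k|\le\ell/4$ be integers, and put $J=vt+k+[-2,3]$. Translate $\Gamma_P$ and $E_P$ by $t$ in time and by $vt+k$ in space, and denote the results by $\Gamma^{t,k}$ and $E^{t,k}$. Then $\Pe(E^{t,k})=\Pe(E_P)$. We claim that
\begin{equation}\label{detect}
\max_{o\in\mathcal G}\int\chi_{t,k}\,d\pi_t^o\ge\frac12\qquad\text{on }E^{t,k}.
\end{equation}

Let $\gamma\in\Gamma^{t,k}$. It is defined on $[t-n,t+n]\supset[-m,m]$, it satisfies $\gamma_t\in J$, and its overall momentum $p$ belongs to $P$.

First, $\gamma$ stays in the strip. This is clear if $T=0$. If $T=\tau$ and $|s|\le\tau$, then the interval $[-2\tau,s]$ has length between $\tau$ and $3\tau$. By \eqref{gammaP}, $p_{-2\tau,s}\in3P$, that is, $v_{-2\tau,s}\in V_P$. Applying this to $s$ and to $t$, we get
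\[
|(\gamma_s-vs)-(\gamma_t-vt)|\le6\tau|V_P|\le\ell/2.
\]
Since $|\gamma_t-vt|\le\ell/4+3$, it follows that $\gamma_s\in K_s$.

Second, $(\gamma_{-m},\gamma_m)\in\mathcal R$. Indeed, $\gamma_{-T}\in K_{-T}$ and $\alpha'$ is Lipschitz, so by \eqref{gammaP} and \eqref{small},
\[
|q^-(\gamma_{-m})-p|\le|p_{-m,-T}-p|+C\ell/n<1/\ell.
\]
In the same way $|q^+(\gamma_m)-p|<1/\ell$. Hence $(\gamma_{-m},\gamma_m)\in R_i$ for $i=\lfloor p\ell\rfloor$.

On $E^{t,k}$, some polymer measure on $[t-n,t+n]$ gives mass at least $1-e^{-3/\nu}$ to $\Gamma^{t,k}$. Its restriction to $[-m,m]$ is an average of the measures $\Pi_{-m,m}^{a,b}$. So there is $(a,b)\in\mathcal R$ such that, with $\Pi_{-m,m}^{a,b}$-probability at least $1-e^{-3/\nu}$, the path stays in the strip and $\gamma_t\in J$. Then $\pi^{a,b}(\gamma_t\notin J)\le e^{-3/\nu}$. By \eqref{vertex}, some vertex $o$ satisfies $\pi^o(\gamma_t\notin J)\le e^{-1/\nu}<1/2$. This proves \eqref{detect}.

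\medskip
\emph{Step 3: the count.} On a connected graph, the maximum of a function is at most its value at one vertex plus the sum of its absolute increments over all edges. Apply this for each $(t,k)$, always with the same base vertex. By \eqref{detect} and \eqref{chi},
\[
\frac12\sum_{t,k}\mathbf 1_{E^{t,k}}\le C(T+1)+\sum_{\text{edges }oo'}\rho(\pi^o,\pi^{o'}).
\]
There are at least $c(T+1)\ell$ pairs $(t,k)$ on the left.

For $T=0$ we use $\rho\le C$ and get $\ell\,\Pe(E_P)\le C+C\eps\ell$. This is the first bound of the main lemma.

For $T=\tau$ we condition on the kicks at times $|t|>T$ and apply Lemma~\ref{key} to each edge. This gives
\[
\tau\ell\,\Pe(E_P)\le C\tau+C\eps\ell\sqrt{\tau\ell}.
\]
By \eqref{scales}, $\sqrt{\ell/\tau}=\tau^{-1/12}$ and $1/\ell\le\eps\tau^{-1/12}$. The second bound follows. \qed

\subsection{Integration by parts along the interface}\label{ibpsec}

\begin{proof}[Proof of Lemma~\ref{key}]
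The second assertion follows from the first by reversing time. To prove the first, add a constant to $g$ so that $0\le g-\tilde g\le1$. Write $\pi=\pi^{g,f}$ and $\tilde\pi=\pi^{\tilde g,f}$, and put
\[
\Delta=\mathcal E(g,f)-\mathcal E(\tilde g,f)\in[0,1].
\]

Evolve the boundary data in the strip: set $g^{-T}=g$ and $g^{t+1}=\mathcal T(g^t+F_t)$, where the integral is over $K_t$. Define $\tilde g^t$ in the same way, and let $D_t=g^t-\tilde g^t$. By \eqref{mono}, $D_t$ is continuous and strictly increasing on $K_t$. It depends only on the kicks at times less than $t$. The integral over $\gamma_{t+1},\dots,\gamma_T$ in \eqref{strip} is the same for both measures, so
\begin{equation}\label{ratio}
\frac{d\tilde\pi_t}{d\pi_t}(x)=\exp\frac{D_t(x)-\Delta}{\nu}.
\end{equation}

For $\beta\in\R$, let $z_t(\beta)$ be the point of $K_t$ at which $D_t$ is closest to $\beta$. This is the interface at level $\beta$. It is continuous in $\beta$ and depends only on the kicks before time $t$. Both measures in \eqref{ratio} have mass one, so $D_t(z_t(\Delta))=\Delta$. Consequently,
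\begin{equation}\label{sign}
\mu_t=\tilde\pi_t-\pi_t\ \text{ has the sign of }x-z_t(\Delta),\text{ and has total mass }0.
\end{equation}

Let $h_t^\beta$ be the indicator function of $[z_t(\beta),vt+\ell+1]$, and put $\sigma(r)=\int_{-\infty}^r\varphi$. Since $\varphi$ is supported in $[-1,1]$,
\[
(\varphi*h_t^\beta)(x)=\sigma(x-z_t(\beta)),\qquad x\in K_t.
\]
Shifting $W_t$ in the direction $h_t^\beta$ shifts $F_t$ in the direction $\varphi*h_t^\beta$, and does not change $h_t^\beta$. By \eqref{strip}, the derivative of $\Delta$ in this direction is $-S_t(\beta)$, where
\[
S_t(\beta)=\int\sigma(x-z_t(\beta))\,\mu_t(dx).
\]
The functions $S_t$ are uniformly bounded and continuous in $\beta$.

For $0<\eta<1$, let $\theta_\eta$ be a smooth non-decreasing function equal to $0$ on $(-\infty,-\eta]$ and to $1$ on $[\eta,\infty)$. Fix $\beta$. Conditionally on all the randomness other than $W_t$, the function $h_t^\beta$ is fixed, and we can integrate by parts in the Gaussian variable $W_t(h_t^\beta)=\int h_t^\beta\,dW_t$. Summing over $t$, we obtain
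\begin{equation}\label{ibp}
\E\Big[\theta_\eta'(\Delta-\beta)\sum_tS_t(\beta)\Big]=-\E\Big[\theta_\eta(\Delta-\beta)\sum_tW_t(h_t^\beta)\Big].
\end{equation}
The variables $W_t(h_t^\beta)$ are martingale differences with variances at most $2\ell+1$. So the right-hand side is at most $\sqrt{(2T+1)(2\ell+1)}$ in absolute value. Integrate \eqref{ibp} over $\beta\in[-1,2]$ and let $\eta\to0$. By bounded convergence,
\begin{equation}\label{Sbound}
\E\sum_tS_t(\Delta)\le C\sqrt{T\ell}.
\end{equation}

It remains to compare $S_t(\Delta)$ with $\rho$. Write $z=z_t(\Delta)$. The function $\sigma$ is non-decreasing, and $|\sigma(r)-\sigma(0)|\ge c\min(|r|,1)$ because $\varphi(0)>0$. By \eqref{sign},
\[
S_t(\Delta)=\int|\sigma(x-z)-\sigma(0)|\,|\mu_t|(dx)\ge c\int\min(|x-z|,1)\,|\mu_t|(dx).
\]
On the other hand, $\mu_t$ has total mass $0$, so \eqref{chi} gives
\[
\sum_k\Big|\int\chi_{t,k}\,d\mu_t\Big|\le\int\sum_k|\chi_{t,k}(x)-\chi_{t,k}(z)|\,|\mu_t|(dx)\le C\int\min(|x-z|,1)\,|\mu_t|(dx).
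\]
Thus $\rho(\pi,\tilde\pi)\le C\sum_tS_t(\Delta)$, and \eqref{Sbound} completes the proof.
\end{proof}

\section{Proof of the straightness lemmas}\label{straightsec}

Put $\xi_{j,k}=\sup_{[k,k+1]}|F_j|$. Since $\varphi$ is smooth and $G_j$ is bounded, $\E e^{\xi_{j,k}}\le C$. We will use the inequality $(\sum w_i)^r\le\sum w_i^r$, valid for $w_i\ge0$ and $0<r\le1$.

\begin{proof}[Proof of Lemma~\ref{shape}]
\emph{Step 1: a rough bound.} We show that
\begin{equation}\label{rough}
|e_m(x)-mL_0(x/m)|\le Cm.
\end{equation}
By the shear we may assume that $x=0$ and $L_0(0)=L_0'(0)=0$. Restricting the integral to $|\gamma_j|\le1/2$ and applying Jensen's inequality gives $e_m(0)\le Cm$. Splitting the integral into unit cubes gives
\[
e^{-A_{0,m}(0,0)}\le\sum_{k_1,\dots,k_{m-1}\in\Z}\exp\Big(Cm-c\sum_{j=0}^{m-1}(k_{j+1}-k_j)^2+\sum_{j=1}^{m-1}\xi_{j,k_j}\Big),
\]
where $k_0=k_m=0$. The kicks are independent, so the mean of the right-hand side is at most $e^{Cm}$. By Jensen's inequality again, $e_m(0)\ge-Cm$.

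\medskip
\emph{Step 2: convexity.} Call a function $r$ \emph{$K$-semiconcave} if $r(x)-Kx^2/2$ is concave. If all functions in a family $(r_\eta)$ are $K$-semiconcave, then so is $-\nu\log\int e^{-r_\eta/\nu}d\eta$, by H\"older's inequality. Hence $A_{s,t}$ is $\kappa$-semiconcave in each variable.

Substitute $\gamma_j=\eta_j+jx/m$ in $A_{0,m}(0,x)$ and use the invariance of the law of the kicks. Then $e_m(x)$ becomes the mean of an expression of the above form, in which $x$ enters only through $\sum_jL_0(\eta_{j+1}-\eta_j+x/m)$. So $e_m$ is $(\kappa/m)$-semiconcave, and in particular continuous.

Taking expectations in \eqref{monge} with $a'-a=b'-b$ shows that $e_m$ is midpoint convex. Thus $e_m$ is convex, and $e_m'$ is $(\kappa/m)$-Lipschitz.

\medskip
\emph{Step 3: concentration.} Let $R(x,y)=A_{s,t}(x,y)-e_{t-s}(y-x)$. We claim that for every unit square $Q$,
\begin{equation}\label{conc}
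\E\exp\big((t-s)^{-1/2}\sup_Q|R|\big)\le C.
\end{equation}
For fixed $(G_j)$, the variable $A_{s,t}(x,y)$ is a Lipschitz function of the white noises, with constant $\|\varphi\|_2\sqrt{t-s}$. Changing one $G_j$ changes it by at most $2G_*$. By Gaussian concentration and Azuma's inequality, $R(x,y)$ is sub-Gaussian with variance parameter $C(t-s)$.

Since $e_{t-s}$ is convex, $R$ is $\kappa$-semiconcave in each variable. A $\kappa$-semiconcave function $r$ satisfies
\[
\sup_{[k,k+1]}|r|\le3\max\big(|r(k-1)|,|r(k)|,|r(k+1)|\big)+C,
\]
as one sees by interpolating for the lower bound and extrapolating for the upper bound. Applying this in each variable, we bound $\sup_Q|R|$ by $C$ plus nine times the maximum of $|R|$ over nine points. This proves \eqref{conc}.

\medskip
\emph{Step 4: the limit.} We show that $\alpha$ exists and that
\begin{equation}\label{rate}
|e_m(mv)-m\alpha(v)|\le C\sqrt m\log(2m).
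\end{equation}
Again we may assume that $v=0$ and $L_0(0)=L_0'(0)=0$. We have
\begin{equation}\label{comp}
e^{-A_{0,m+m'}(0,0)/\nu}=\int e^{-[A_{0,m}(0,y)+F_m(y)+A_{m,m+m'}(y,0)]/\nu}\,dy .
\end{equation}
Restricting to $|y|\le1/2$ and using Jensen's inequality and Step 2, we get $e_{m+m'}(0)\le e_m(0)+e_{m'}(0)+C$. So $e_m(0)/m$ converges, and the limit is finite by \eqref{rough}.

For the reverse inequality take $m'=m$ and $\beta=m^{-1/2}$. Raise \eqref{comp} to the power $\nu\beta\le1$ and split the integral into unit intervals. The three terms in the exponent are independent, so \eqref{conc} gives
\[
\E e^{-\beta A_{0,2m}(0,0)}\le C\sum_{k\in\Z}\ \sup_{y\in[k,k+1]}e^{-\beta(e_m(y)+e_m(-y))}.
\]
By convexity and \eqref{rough},
\[
e_m(y)+e_m(-y)-2e_m(0)\ge\max\big(0,\ cy^2/m-Cm\big).
\]
The sum is therefore at most $Cm\,e^{-2\beta e_m(0)}$. By Jensen's inequality, $e_{2m}(0)\ge2e_m(0)-\sqrt m\log(Cm)$. Hence $|e_{2m}(0)-2e_m(0)|\le C\sqrt m\log(2m)$, and summing over successive doublings gives \eqref{rate}.

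By Step 2 and \eqref{rough}, $\alpha$ is convex, $\alpha'$ is $\kappa$-Lipschitz, and $|\alpha-L_0|\le C$. Finally, a bounded function $r$ on $\R$ with $K$-Lipschitz derivative satisfies $|r'|\le2\sqrt{K\sup|r|}$. Applying this to $\alpha-L_0$ and to $e_m-m\alpha(\cdot/m)$ gives the bounds on the derivatives.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{straight}]
Let $\Omega_n$ be the event that for all $-n\le s<t\le n$ and all $x,y\in\R$,
\begin{align*}
\Big|A_{s,t}(x,y)-(t-s)\,\alpha\Big(\frac{y-x}{t-s}\Big)\Big|&\le C_0\sqrt{t-s}\,\log(n+|x|+|y|),\\
|F_t(x)|&\le C_0\log(n+|x|).
\end{align*}
Use \eqref{conc}, \eqref{rate} and the exponential moment of $\xi_{j,k}$, and take a union bound over times and unit squares. For a large enough constant $C_0$ this gives $\Pe(\Omega_n)\ge1-C/n$. From now on we work on $\Omega_n$.

For $s<t<u$ define the excess of a path by
\[
X_{s,t,u}=(t-s)\alpha(v_{s,t})+(u-t)\alpha(v_{t,u})-(u-s)\alpha(v_{s,u})\ge0.
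\]
Write $x,y,z$ for $\gamma_s,\gamma_t,\gamma_u$, and let $\bar y$ be the value at time $t$ of the linear interpolation between $x$ and $z$. Since $|\alpha-L_0|\le C$,
\begin{equation}\label{quad}
X_{s,t,u}\ge c(y-\bar y)^2/n-Cn.
\end{equation}
Given $x$ and $z$, the polymer density of $y$ is
\[
\exp\Big(-\frac1\nu\big[A_{s,t}(x,y)+F_t(y)+A_{t,u}(y,z)-A_{s,u}(x,z)\big]\Big).
\]
If $|x|,|z|\le N^2$, this is at most
\[
\exp\Big(-\frac1\nu\big[X_{s,t,u}-C\sqrt{u-s}\,\log(N+|y|)\big]\Big).
\]
By \eqref{quad}, the last expression is at most $e^{-|y|/\nu}$ for $|y|\ge N^3$. Recall that $\nu\le1$. Hence, for a large enough constant $C_1$ and $|x|,|z|\le N^2$, the inequality
\begin{equation}\label{excess}
X_{s,t,u}\le C_1\sqrt{u-s}\,\log N
\end{equation}
fails with conditional probability at most $N^{-6/\nu}$.

We apply this first to the triples $(-n,t,n)$. By \eqref{quad}, the inequality \eqref{excess} for these triples implies that $|\gamma_t|\le N^2$ for all $t$. We then apply it to the remaining triples. It follows that \eqref{excess} holds for all triples, outside a set of paths of measure at most $(2n+1)^3N^{-6/\nu}\le N^{-1/\nu}$.

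Consider a path that satisfies \eqref{excess} for all triples. A convex function with $\kappa$-Lipschitz derivative satisfies
\[
\alpha(v)-\alpha(w)-\alpha'(w)(v-w)\ge\frac{(\alpha'(v)-\alpha'(w))^2}{2\kappa}.
\]
Taking $w=v_{s,u}$, we obtain
\[
(t-s)(p_{s,t}-p_{s,u})^2+(u-t)(p_{t,u}-p_{s,u})^2\le2\kappa X_{s,t,u}.
\]
So if two time intervals $I\subset I'$ share an endpoint and $|I'|\le2|I|$, their momenta differ by at most $C\sqrt{\log N}\,|I|^{-1/4}$.

Starting from $[s,t]$, double the interval to the right until it reaches $n$, and then to the left until it reaches $-n$, shortening the last step in each direction if necessary. All but at most two steps double the length. The changes of momentum therefore sum to at most $C\sqrt{\log N}\,(t-s)^{-1/4}$, which is \eqref{str}.
\end{proof}

\end{document}
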